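\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{claim}[theo]{Claim}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{example}[theo]{Example}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\irr}{{\rm irr}}
\newcommand{\NS}{{\rm NS}}

\title{On the degree of irrationality of abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} We compute the degree of irrationality of every complex abelian surface. It is $3$ if the surface has a polarization of type $(1,d)$ with $d$ dividing $6$, and it is $4$ otherwise. In particular, all Jacobians of genus $2$ curves and all products of two elliptic curves are birational to triple planes. In the last section we deduce the values of the stable, unirational and cohomological variants of this invariant.
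\end{abstract}

\section{Introduction}
The degree of irrationality $\irr(X)$ of a complex projective variety $X$ is the smallest index of a purely transcendental subfield in $\CC(X)$. It extends to higher dimension the gonality of a curve, and we refer to \cite{BDELU} for a general discussion. Its exact value is known for few classes of varieties, and then usually only for the very general member. This paper deals with abelian surfaces, with no genericity assumption.

For an abelian surface $A$, one has
\begin{eqnarray}\label{eqbounds} 3\leq \irr(A)\leq 4.\end{eqnarray}
The lower bound is due to Alzati and Pirola \cite{AP}. The upper bound was proved by Chen \cite{chen} for very general polarized abelian surfaces, and by Chen and Stapleton \cite{CS} for all abelian surfaces. The problem, which goes back to Yoshihara \cite{yoshihara}, is thus to decide which abelian surfaces have a rational map of degree $3$ to $\PP^2$.

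Tokunaga and Yoshihara \cite{TY} constructed such a map when $A$ contains a smooth curve of genus $3$, hence on the general surface of type $(1,2)$. Yoshihara \cite{yoshihara} treated the square of an elliptic curve with complex multiplication, and Moretti \cite{moretti} the very general surface of type $(1,6)$. In the other direction, Martin \cite{martin} proved that $\irr(A)=4$ if $12$ is not in the image of the intersection pairing ${\rm Sym}^2\NS(A)\rightarrow\ZZ$. This applies to the very general surface of type $(1,d)$ when $d$ does not divide $6$. To our knowledge, the question remained open for the very general surfaces of types $(1,1)$ and $(1,3)$, for the product of two general elliptic curves, and for infinitely many families of surfaces of Picard number $2$. Our main result answers it in all cases.

\begin{theo}\label{theomain} Let $A$ be a complex abelian surface. If $A$ has a polarization of type $(1,1)$, $(1,2)$, $(1,3)$ or $(1,6)$, then $\irr(A)=3$. Otherwise $\irr(A)=4$.
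\end{theo}

A class of positive square in $\NS(A)$ is ample up to sign. The condition thus says that the quadratic form
$$\chi(x):=\frac{x^2}{2}$$
on $\NS(A)$ takes one of the values $1,\,2,\,3,\,6$.

There are two new ingredients in the proof. The first one is an explicit construction, starting from a point of order $3$, which is given in Section \ref{secexist}.

\begin{theo}\label{theoexist} Every abelian surface with a polarization of type $(1,1)$ or $(1,3)$ has degree of irrationality $3$. In particular $\irr(JC)=3$ for every smooth curve $C$ of genus $2$, and $\irr(E_1\times E_2)=3$ for all elliptic curves $E_1,\,E_2$.
\end{theo}

The second one is the following obstruction, for which the target need not be rational.

\begin{theo}\label{theoobs} Let $A$ be an abelian surface and let $Y$ be a smooth projective surface with $p_g(Y)=q(Y)=0$. If there is a dominant rational map $A\dashrightarrow Y$ of degree $3$, then $A$ has a polarization of type $(1,d)$ with $d$ dividing $6$.
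\end{theo}

For Picard number $1$ and $Y$ rational, this is Martin's theorem, and our proof in Section \ref{secobs} begins with a version of his computation. A map of degree $3$ determines an endomorphism of $\NS(A)$ of trace $12$. We then locate its eigenvalues by applying the Hodge index theorem both on $Y$ and on a blow-up of $A$. This bounds the discriminant of a hyperbolic sublattice of $\NS(A)$, and the geometry of numbers provides the polarization. The conclusion is strictly stronger than the divisibility condition of \cite{martin}, as Example \ref{exsimple} shows.

We finally consider three variants of $\irr(X)$. Following \cite{BDELU}, let ${\rm stabirr}(X)$ be the minimum of the numbers $\irr(X\times\PP^r)$, $r\geq0$, and let ${\rm uniirr}(X)$ be the minimum of the numbers $\irr(T)$, where $T\dashrightarrow X$ is dominant and generically finite. Following \cite{voisin}, let ${\rm cohirr}(X)$ be the smallest degree of a dominant generically finite rational map from $X$ to a smooth projective variety with no nonzero holomorphic form of positive degree. We prove in Section \ref{secvariants}

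\begin{coro}\label{corovariants} For every abelian surface $A$, with dual $\widehat{A}$, one has
$${\rm cohirr}(A)={\rm stabirr}(A)=\irr(A)=\irr(\widehat{A}),\qquad {\rm uniirr}(A)=3.$$
\end{coro}

\section{Construction of maps of degree three\label{secexist}}
\subsection{The lower bound}
We recall the argument of \cite{AP} in the form that we need. It will allow us to prove only upper bounds for the degrees of the maps constructed below.

\begin{lemm}\label{lelower} Let $T$ be a smooth projective surface dominating an abelian surface, and let $Y$ be a smooth projective surface with $p_g(Y)=q(Y)=0$. Then a dominant rational map $T\dashrightarrow Y$ has degree at least $3$.
\end{lemm}
\begin{proof} There are holomorphic $1$-forms $\alpha,\,\beta$ on $T$ with $\alpha\wedge\beta\not=0$, so the degree is not $1$. If it is $2$, let $\iota$ be the birational involution of $T$ over $Y$. The trace of a holomorphic form on $T$ is holomorphic on $Y$, hence zero in positive degree. Thus $\iota^*$ acts by $-1$ on each of $\alpha$, $\beta$ and $\alpha\wedge\beta$, which is absurd.
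\end{proof}

\subsection{Proof of Theorem \ref{theoexist}}
A principally polarized abelian surface is either a product of two elliptic curves or the Jacobian of a smooth curve of genus $2$ (see \cite[Chapter 11]{BL}). We treat the two cases separately. In each of them we record the divisor of one of the two coordinates of the map, as this will give the result for the type $(1,3)$.

\begin{prop}\label{proproduct} Let $B=E_1\times E_2$ and let $p_i\in E_i$ be points of order $3$. There exist $a,\,w\in\CC(B)$ such that $[\CC(B):\CC(a,w)]\leq3$ and
$${\rm div}\,w=3\big({\rm pr}_2^*((p_2)-(0))-{\rm pr}_1^*((p_1)-(0))\big).$$
\end{prop}
\begin{proof} Choose functions $x_i,\,s_i$ on $E_i$ with
$${\rm div}\,x_i=(p_i)+(-p_i)-2(0),\qquad {\rm div}\,s_i=3(p_i)-3(0).$$
They have degrees $2$ and $3$, so they generate $\CC(E_i)$. Let $\bar{s}_i:=(-1)^*s_i$. The function $s_i+\bar{s}_i$ is even and its only pole is at $0$, of order at most $3$. After rescaling $s_i$, we thus have
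\begin{eqnarray}\label{eqell} s_i\bar{s}_i=x_i^3,\qquad s_i+\bar{s}_i=G_i(x_i),\end{eqnarray}
where $G_i\in\CC[X]$ has degree $\leq1$. We set
$$a=\frac{x_2}{x_1},\qquad w=\frac{s_2}{s_1},\qquad \bar{w}=\frac{\bar{s}_2}{\bar{s}_1}=\frac{a^3}{w},\qquad K=\CC(a,w).$$
We have $w\not=\bar{w}$, since $s_i/\bar{s}_i$ is nonconstant. By (\ref{eqell}),
$$s_1+\bar{s}_1=G_1(x_1),\qquad ws_1+\bar{w}\bar{s}_1=G_2(ax_1).$$
Solving this linear system gives $s_1=P(x_1)$, with $P\in K[X]$ of degree $\leq1$. Hence $K(x_1)$ contains $s_1$, $x_2=ax_1$ and $s_2=ws_1$, so it is equal to $\CC(B)$. Finally $x_1$ is a root of the cubic polynomial $X^3-P(G_1-P)\in K[X]$.
\end{proof}

Let now $C$ be a smooth curve of genus $2$. Its Jacobian is birational to the symmetric product $C^{(2)}$. For $p\in C$, we denote by $C_p$ the curve $p+C\subset C^{(2)}$. The assignment $p\mapsto C_p$ induces an isomorphism
\begin{eqnarray}\label{eqpic}{\rm Pic}^0(C)\cong{\rm Pic}^0(C^{(2)})={\rm Pic}^0(JC).\end{eqnarray}
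Let $\iota$ be the hyperelliptic involution. Every $\eta\in{\rm Pic}^0(C)$ can be written as $\OO_C(p-q)$, because $K_C\otimes\eta$ has a nonzero section, whose divisor we can write as $p+\iota q$.

\begin{prop}\label{projac} Let $\eta=\OO_C(p-q)$ have order $3$. There exist $a,\,w\in\CC(C^{(2)})$ such that $[\CC(C^{(2)}):\CC(a,w)]\leq3$ and ${\rm div}\,w=3(C_p-C_q)$.
\end{prop}
\begin{proof} We use the classical equation of $C$ attached to a point of order $3$ of $JC$. Let $s$ be a function with divisor $3p-3q$, and let $\bar{s}:=\iota^*s$. We choose a coordinate $x$ on $C/\iota=\PP^1$, and we rescale $s$, as follows.

\smallskip

(i) If $q\not=\iota p$, we take $x(p)=0$ and $x(q)=\infty$. Then ${\rm div}(s\bar{s})=3\,{\rm div}\,x$, and we can assume $s\bar{s}=x^3$.

(ii) If $q=\iota p$, we take $x(p)=\infty$. Then ${\rm div}(s\bar{s})=0$, and we can assume $s\bar{s}=1$.

\smallskip

\noindent Let $N(X)=X^3$ in case (i) and $N(X)=1$ in case (ii). The function $s+\bar{s}$ is invariant under $\iota$ and its polar divisor is at most $3(q+\iota q)$. So in both cases
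\begin{eqnarray}\label{eqgenus2} s\bar{s}=N(x),\qquad s+\bar{s}=G(x),\end{eqnarray}
with $G\in\CC[X]$ of degree $\leq3$. As $x$ and $s$ have degrees $2$ and $3$, they generate $\CC(C)$. Since $C$ is not rational, it follows that $G^2-4N$ is not a square in $\CC[X]$, and that $s/\bar{s}=s^2/N(x)$ is not constant.

Denote by $x_i,\,s_i,\,\bar{s}_i$ the pull-backs of these functions to $C\times C$ by the two projections. Let $a=x_1x_2$ in case (i) and $a=x_1+x_2$ in case (ii), and set
$$w=s_1s_2,\qquad\bar{w}=\bar{s}_1\bar{s}_2=\frac{N(a)}{w},\qquad K=\CC(a,w).$$
These functions are symmetric, so $K\subset\CC(C^{(2)})$, and $w$ has the desired divisor. We have $w\not=\bar{w}$, since $s/\bar{s}$ is not constant. By (\ref{eqgenus2}),
$$s_1+\bar{s}_1=G(x_1),\qquad \bar{w}s_1+w\bar{s}_1=N(x_1)G(x_2)=G^*(x_1),$$
where $G^*(X)=X^3G(a/X)$ in case (i) and $G^*(X)=G(a-X)$ in case (ii). In both cases $G^*$ is a polynomial of degree $\leq 3$ with coefficients in $K$. We get
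$$s_1=P(x_1),\qquad P:=\frac{G^*-wG}{\bar{w}-w}\in K[X],\qquad{\rm deg}\,P\leq3.$$
Hence $K(x_1)$ contains $s_1,\,x_2,\,s_2$, so it is equal to $\CC(C\times C)$.

The element $x_1$ is a root of $P(G-P)-N\in K[X]$, which has degree $\leq6$. This polynomial is not zero. Indeed, we would otherwise have $G^2-4N=(G-2P)^2$ in $K[X]$, while $G^2-4N$ has a complex root of odd multiplicity. Thus $[\CC(C\times C):K]\leq6$, that is, $[\CC(C^{(2)}):K]\leq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoexist}] A subfield of finite index in the function field of a surface has transcendence degree $2$, so it is purely transcendental if it is generated by two elements. The principally polarized case thus follows from Propositions \ref{proproduct} and \ref{projac}, and Lemma \ref{lelower}.

Assume that $A$ has a polarization of type $(1,3)$. There is then an isogeny $A\rightarrow B$ of degree $3$, with $B$ principally polarized (see \cite[Section 4.1]{BL}). It is the cyclic \'etale cover attached to an element $\eta\in{\rm Pic}^0(B)$ of order $3$. Thus $\CC(A)=\CC(B)(w^{1/3})$ for any function $w$ whose divisor, on $B$ or on a blow-up of $B$, is of the form $3D$ with $D$ of class $\eta$.

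If $B=E_1\times E_2$ and $\eta$ is pulled back from one factor, then $A$ is a product of elliptic curves and we are done. In all other cases, Proposition \ref{proproduct}, or Proposition \ref{projac} together with (\ref{eqpic}), provides such a function $w$ and a function $a$ with $[\CC(B):\CC(a,w)]\leq3$. Adjoining $w^{1/3}$ to both fields, we obtain
$$[\CC(A):\CC(a,w^{1/3})]\leq3,$$
and we conclude by Lemma \ref{lelower}.
\end{proof}

\subsection{Polarizations of types $(1,2)$ and $(1,6)$}
The constructions in this subsection are those of Tokunaga and Yoshihara \cite{TY} and of Moretti \cite{moretti}. We check that the surfaces on which they can degenerate are covered by the cases already treated.

\begin{prop}\label{pro12} If $A$ has a polarization $L$ of type $(1,2)$, then $\irr(A)=3$.
\end{prop}
\begin{proof} By Theorem \ref{theoexist}, we can assume that $A$ is not a product of elliptic curves. The pencil $|L|$ then has no fixed component and has four distinct base points (see \cite[Section 10.1]{BL}). As $L^2=4$, its members meet transversally at these points. Hence $\CC(A)$ is the function field of a smooth curve $\Gamma$ of genus $3$ over $\CC(t)$, and a base point provides a rational point $p$ of $\Gamma$. The line bundle $K_\Gamma(-p)$ has degree $3$ and two independent sections. Their ratio $h$ satisfies $[\CC(A):\CC(t,h)]\leq3$.
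\end{proof}

\begin{prop}\label{pro16} If $A$ has a polarization $L$ of type $(1,6)$, then $\irr(A)=3$.
\end{prop}
\begin{proof} By Theorem \ref{theoexist} and Proposition \ref{pro12}, we can assume that $\chi$ takes none of the values $1,\,2,\,3$ on $\NS(A)$. The alternating form $c_1(L)$ has type $(2,6)$ on a suitable sublattice of index $2$ in $H_1(A,\ZZ)$. There are thus an isogeny $\pi:A'\rightarrow A$ of degree $2$ and an ample line bundle $L'$ of type $(1,3)$ on $A'$, such that $\pi^*L$ is numerically equivalent to $2L'$. Let $V:=\pi_*L'$. We have $\pi^*V=L'\oplus \tau^*L'$, where $\tau$ is a translation. So $V$ is a vector bundle of rank $2$ with
$$c_1(V)=c_1(L),\qquad c_2(V)=3,\qquad h^0(A,V)=3.$$

\begin{claim}\label{claimzero} No nonzero section of $V$ vanishes along a curve.
\end{claim}
\begin{proof} Assume that a section has a nonzero divisor of zeros $D$. The induced section of $V(-D)$ has isolated zeros, so that
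\begin{eqnarray}\label{eqc2} 0\leq c_2(V(-D))=3-D\cdot L+D^2.\end{eqnarray}
Furthermore $\pi^*\OO_A(D)$ maps nontrivially to $L'$ or to $\tau^*L'$, which gives $(L-2D)\cdot L\geq0$, that is, $D\cdot L\leq6$. If $D^2>0$, the Hodge index theorem gives $12D^2\leq36$, so $\chi(D)=1$, which is excluded. Hence $D^2=0$, and $n:=D\cdot L$ satisfies $1\leq n\leq3$ by (\ref{eqc2}). But then $\chi(L+kD)=6+kn$ lies between $1$ and $n$ for some integer $k$, which is excluded as well.
\end{proof}

The evaluation map $H^0(A,V)\otimes\OO_A\rightarrow V$ is surjective on a dense open set $U$. Otherwise the saturation of its image would be a line bundle with three independent sections, contradicting Claim \ref{claimzero}. Consider the morphism
$$U\rightarrow\PP(H^0(A,V))=\PP^2$$
which sends $x$ to the line of sections vanishing at $x$. Each fiber is contained in the zero locus of a nonzero section, which has length $c_2(V)=3$ by Claim \ref{claimzero}. This map is thus dominant of degree $\leq3$.
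\end{proof}

\section{The N\'eron--Severi lattice of a triple cover\label{secobs}}
This section is devoted to Theorem \ref{theoobs}. Let $f:A\dashrightarrow Y$ be dominant of degree $3$, with $p_g(Y)=q(Y)=0$. The fibers of $f$ define a rational map $\phi:Y\dashrightarrow A^{(3)}$. After blowing up $Y$, we can assume that $\phi$ is a morphism. We then choose a resolution of the indeterminacies of $f$
$$b:S\rightarrow A,\qquad g:S\rightarrow Y,$$
with $S$ smooth projective and $b$ birational. For every $z\in S$, the point $b(z)$ belongs to the support of $\phi(g(z))$, since this is a closed condition which holds generically. Consequently, {\it every curve contracted by $g$ is contracted by $b$}.

We consider the maps induced on cohomology
$$u:=b_*g^*,\qquad v:=g_*b^*,\qquad Q:=u\circ v:H^*(A,\ZZ)\rightarrow H^*(A,\ZZ).$$
The maps $u$ and $v$ are adjoint for the intersection pairings. As $p_g(Y)=0$, the unimodular lattice $H^2(Y,\ZZ)/{\rm torsion}$ consists of divisor classes. If $(e_i)$ and $(e_i^*)$ are dual bases of this lattice, we have
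\begin{eqnarray}\label{eqtensor} Q(x)=\sum_i\,(x\cdot u(e_i))\,u(e_i^*)\quad{\rm for}\,\,x\in H^2(A,\ZZ).\end{eqnarray}
In degree $2$, the map $Q$ is thus given by a symmetric tensor in $\NS(A)\otimes_\ZZ\NS(A)$. In particular its image is contained in $\NS(A)$.

\subsection{Trace and eigenvalues}
The following lemma is essentially the computation made by Martin in \cite{martin}.

\begin{lemm}\label{letrace} The trace of $Q$ on $\NS(A)$ is $12$.
\end{lemm}
\begin{proof} The map $Q$ is induced by the correspondence
$$W:=(b\times b)_*(g\times g)^*\Delta_Y.$$
The $2$-cycle $(g\times g)^*\Delta_Y$ is supported on $S\times_YS$, which has dimension $2$. The components which dominate $Y$ appear with multiplicity $1$, as $g$ is generically \'etale. The other $2$-dimensional components are products of curves contracted by $g$, and they are contracted by $b\times b$. Hence
$$W=\Delta_A+Z,$$
where $Z\subset A\times A$ is the closure of the set of pairs of distinct points in a general fiber of $f$.

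Since $q(Y)=0$, the sum in $A$ of the three points of $\phi(y)$ is a constant $c$. Let $\mu:A\times A\rightarrow A$ be the sum map. For a general point $(x,x')$ of any component of $Z$, the third point in the fiber of $f$ is $c-\mu(x,x')$. A general point of $A$ is the third point of exactly two ordered pairs, so $\mu$ has degree $2$ on $Z$. It has degree $16$ on $\Delta_A$, and therefore
$$W\cdot\mu^{-1}(0)=18.$$

On the other hand, $\mu^{-1}(0)$ is the graph of $-1_A$, which acts by $(-1)^i$ on $H^i(A,\QQ)$. The Lefschetz formula thus gives
$$18=\sum_{i=0}^4{\rm Tr}\,(Q_{\mid H^i(A,\QQ)}).$$
The map $Q$ is the multiplication by $3$ in degrees $0$ and $4$. It vanishes in degrees $1$ and $3$, since $b_1(Y)=b_3(Y)=0$. Its trace on $H^2(A,\QQ)$, which is also its trace on $\NS(A)$, is thus $12$.
\end{proof}

\begin{lemm}\label{leineq} For $e\in\NS(Y)_\RR$ and $x\in\NS(A)_\RR$, one has
$$u(e)^2\geq3e^2,\qquad v(x)^2\geq3x^2.$$
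\end{lemm}
\begin{proof} The class $g^*e-b^*u(e)$ is orthogonal to $b^*\NS(A)$, and the class $b^*x-\frac{1}{3}g^*v(x)$ is orthogonal to $g^*\NS(Y)$. Each of these two subgroups of $\NS(S)$ contains a class of positive square. By the Hodge index theorem on $S$, our two classes have nonpositive squares. These squares are respectively $3e^2-u(e)^2$ and $x^2-\frac13v(x)^2$.
\end{proof}

Let $M\subset\NS(A)$ be the saturation of $Q(\NS(A))$, and let $r\leq4$ be its rank. If $x$ is ample, Lemma \ref{leineq} gives $Q(x)^2\geq9x^2>0$. By the Hodge index theorem, $M$ is thus a nondegenerate even lattice of signature $(1,r-1)$. As $Q$ is self-adjoint, its kernel on $\NS(A)$ is $M^\perp$. Hence $Q$ restricts to an automorphism $Q_M$ of $M_\QQ$, which has trace $12$ by Lemma \ref{letrace}.

The symmetric tensor appearing in (\ref{eqtensor}) belongs to $M_\QQ\otimes M_\QQ$. As it is integral and $M$ is a direct summand of the group $\NS(A)$, it belongs to $M\otimes_\ZZ M$. In a basis of $M$ with Gram matrix $\Gamma$, we can thus write
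\begin{eqnarray}\label{eqmatrix} Q_M=R\,\Gamma,\end{eqnarray}
where $R$ is an integral symmetric matrix with ${\rm det}\,R\not=0$. We denote $|{\rm det}\,\Gamma|$ by ${\rm disc}\,M$.

\begin{lemm}\label{leeigen} The eigenvalues of $Q_M$ are real, and can be ordered so that
$$\lambda_1\geq3\geq\lambda_2\geq\ldots\geq\lambda_r>0.$$
\end{lemm}
\begin{proof} Consider the symmetric bilinear form
$$\Phi(x,y):=Q(x)\cdot y=v(x)\cdot v(y)$$
on $M_\RR$. It is nondegenerate, and $\Phi(x,x)\geq3x^2$ by Lemma \ref{leineq}. In particular it has a positive direction, and it has only one by the Hodge index theorem on $Y$. Its signature is thus $(1,r-1)$.

Fix a Euclidean scalar product $I$ on $M_\RR$. For small $\epsilon>0$, the form $\Phi_\epsilon:=\Phi+\epsilon I$ still has signature $(1,r-1)$, and the form
$$P_\epsilon(x,y):=\Phi_\epsilon(x,y)-3\,x\cdot y$$
is positive definite. Choose a basis $x_1,\ldots,x_r$ which is orthogonal both for $P_\epsilon$ and for the intersection form, with $x_1^2>0$ and $x_i^2<0$ for $i\geq2$. The endomorphism $Q_\epsilon$ defined by $Q_\epsilon(x)\cdot y=\Phi_\epsilon(x,y)$ is diagonal in this basis, with eigenvalues
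$$\lambda_{i,\epsilon}=\frac{\Phi_\epsilon(x_i,x_i)}{x_i^2}=3+\frac{P_\epsilon(x_i,x_i)}{x_i^2}.$$
Thus $\lambda_{1,\epsilon}>3$, and $\lambda_{i,\epsilon}<3$ for $i\geq2$. As $\Phi_\epsilon(x_1,x_1)>0$, the signature of $\Phi_\epsilon$ forces $\Phi_\epsilon(x_i,x_i)<0$, that is, $\lambda_{i,\epsilon}>0$, for $i\geq2$. The lemma follows by letting $\epsilon$ tend to $0$, since $Q_\epsilon$ tends to $Q_M$, which is invertible.
\end{proof}

\begin{coro}\label{corodisc} (i) If a positive integer $m$ divides all the values of $\chi$ on $M$, then $m$ divides $6$.

(ii) For $r=2,\,3,\,4$, one has respectively ${\rm disc}\,M\leq27,\,64,\,81$.
\end{coro}
\begin{proof} (i) The entries of $\Gamma$ are then divisible by $m$, and its diagonal entries by $2m$. As $R$ is integral and symmetric, $2m$ divides ${\rm Tr}\,(R\,\Gamma)=12$.

(ii) By (\ref{eqmatrix}), we have ${\rm disc}\,M\leq\lambda_1\cdots\lambda_r$. The $\lambda_i$ are positive with sum $12$, so their product is at most $(12/r)^r$, which gives the result for $r=3,\,4$. For $r=2$, the product is $\lambda_2(12-\lambda_2)$ with $0<\lambda_2\leq3$, hence it is at most $27$.
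\end{proof}

\subsection{Proof of Theorems \ref{theoobs} and \ref{theomain}}
It remains to prove a statement about lattices.

\begin{prop}\label{prolattice} Let $M$ be an even lattice of signature $(1,r-1)$, with $2\leq r\leq4$, on which $\chi$ takes none of the values $1,\,2,\,3,\,6$. Let $m\geq4$ be the smallest positive value of $\chi$. Then one of the following holds:

(i) All the values of $\chi$ are divisible by $m$.

(ii) For $r=2,\,3,\,4$, one has respectively ${\rm disc}\,M>28,\,73,\,171$.
\end{prop}
\begin{proof} Let $l\in M$ satisfy $\chi(l)=m$. It is primitive by minimality of $m$. For $x\in M\setminus\ZZ l$, the number
$$\delta(x):=(l\cdot x)^2-l^2x^2$$
is positive, and it depends only on $\pm x$ modulo $l$. To study it, we can thus assume that $\beta:=l\cdot x$ satisfies $0\leq\beta\leq m$. Writing $\chi(x)=-\gamma$, we have
$$\delta(x)=\beta^2+4m\gamma>0.$$
This gives $\chi(x)<m$, hence $\gamma\geq0$ by minimality of $m$. Next, $\beta$ and $\gamma$ are not both zero, so $\chi(l-x)=m-\beta-\gamma$ is smaller than $m$, hence nonpositive. We have shown that
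\begin{eqnarray}\label{eqgamma}\gamma\geq m-\beta\geq0.\end{eqnarray}

\smallskip

{\it Case where $\gamma=0$ for some $x$.} Then $\beta=m$, and both classes $e=x$ and $e=l-x$ satisfy $e^2=0$ and $e\cdot l=m$. For such a class, let $n$ be the positive generator of $e\cdot M\subset\ZZ$, so that $n$ divides $m$. For any $y\in M$ with $e\cdot y=n$, the integer
$$\chi(y+ke)=\chi(y)+kn$$
lies between $1$ and $n$ for some $k\in\ZZ$. By minimality of $m$, we conclude that $n=m$ and that $m$ divides $\chi(y)$.

Applying this to both classes, we get $l\cdot M\subset m\ZZ$. Hence $\chi(y+kl)\equiv\chi(y)$ modulo $m$ for all $y\in M$ and $k\in\ZZ$. Given $y$, we can choose $k$ such that $x\cdot(y+kl)=m$, and then $m$ divides $\chi(y+kl)$. So (i) holds.

\smallskip

{\it Case where $\gamma\geq1$ for all $x$.} We claim that $\delta(x)>7m$ for all $x\in M\setminus\ZZ l$. If $\beta=m$, then $\delta(x)\geq m^2+4m\geq8m$. If $\beta\leq m-1$, then (\ref{eqgamma}) gives
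$$\delta(x)\geq(2m-\beta)^2\geq(m+1)^2,$$
which proves the claim when $m\geq5$, and also when $m=4$ and $\beta\leq2$. Finally let $m=4$ and $\beta=3$. As $\chi(l+x)=7-\gamma$ is not equal to $6$, we have $\gamma\geq2$ and $\delta(x)\geq41$. The claim is proved.

Let $M'$ be the orthogonal projection of $M$ to $l^\perp\subset M_\RR$, equipped with the opposite of the intersection form. It is a Euclidean lattice of rank $k=r-1$ and determinant $({\rm disc}\,M)/2m$. The projection of $x$ has square $\delta(x)/2m$, so the minimum $\nu$ of the form on $M'\setminus\{0\}$ is greater than $7/2$. The classical values of the Hermite constants (see \cite[Chapter II]{cassels}) give
$$\nu^k\leq c_k\,{\rm det}\,M',\qquad c_1=1,\quad c_2=\frac43,\quad c_3=2.$$
As $2m\geq8$, we get ${\rm disc}\,M>\frac{8}{c_k}\left(\frac72\right)^k$. For $k=1,\,2,\,3$, this number is $28$, $\frac{147}{2}$, $\frac{343}{2}$, so (ii) holds.
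\end{proof}

\begin{proof}[Proof of Theorem \ref{theoobs}] Assume that $\chi$ takes none of the values $1,\,2,\,3,\,6$ on the lattice $M\subset\NS(A)$ constructed above. Its smallest positive value $m$ then does not divide $6$. By Corollary \ref{corodisc}(i), $m$ does not divide all the values of $\chi$ on $M$, and in particular $r\geq2$. We are thus in case (ii) of Proposition \ref{prolattice}, which contradicts Corollary \ref{corodisc}(ii). Hence $A$ has an ample class $l$ such that $d:=\chi(l)$ divides $6$. As $d$ is squarefree, $l$ has type $(1,d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}] If $A$ has a polarization of one of the four types, then $\irr(A)=3$ by Theorem \ref{theoexist} and Propositions \ref{pro12} and \ref{pro16}. Otherwise $\irr(A)\not=3$ by Theorem \ref{theoobs}, hence $\irr(A)=4$ by (\ref{eqbounds}).
\end{proof}

\begin{example}\label{exsimple}{\rm The lattice $\langle16\rangle\oplus\langle-2\rangle$ embeds primitively in the sum of three hyperbolic planes. By the surjectivity of the period map \cite{shioda}, it is the N\'eron--Severi lattice of an abelian surface $A$. The image of ${\rm Sym}^2\NS(A)\rightarrow\ZZ$ is $2\ZZ$, so the criterion of \cite{martin} does not apply. However, the form $\chi=8x^2-y^2$ only takes the values $0,\,4,\,7$ modulo $8$. Thus $\irr(A)=4$.}
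\end{example}

\section{Other measures of irrationality\label{secvariants}}
We conclude with the proof of Corollary \ref{corovariants}. The stable case rests on the following lemma, whose proof uses Mumford's argument \cite{mumford} with the trace of the holomorphic $2$-form.

\begin{lemm}\label{lestable} If $\irr(A\times\PP^r)\leq3$ for some $r\geq0$, then $\irr(A\times\PP^r)=\irr(A)=3$.
\end{lemm}
\begin{proof} Let $f:A\times\PP^r\dashrightarrow\PP^{r+2}$ be dominant of degree $k\leq3$. The projections to $A$ of its fibers define a rational map $\phi:\PP^{r+2}\dashrightarrow A^{(k)}$. Let $Y$ be the closure of its image. A smooth projective model $\Omega$ of the Galois closure of $f$ has $k$ dominant morphisms $x_1,\ldots,x_k$ to $A$, and the image $Z$ of $\Omega$ in $A^k$ is finite over $Y$.

Let $\sigma$ be a nonzero holomorphic $2$-form on $A$. As $\PP^{r+2}$ has no nonzero holomorphic form of positive degree, the map $\sum_ix_i$ is constant and $\sum_ix_i^*\sigma=0$. The fibers of the sum map $A^k\rightarrow A$ have dimension $2k-2$, and the form $\sum_i{\rm pr}_i^*\sigma$ is nondegenerate on them. Since $Z$ is isotropic in such a fiber, we have ${\rm dim}\,Z\leq k-1$. But $Z$ dominates $A$, so $k=3$ and ${\rm dim}\,Y=2$. The surface $Y$ is unirational, hence rational.

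Let $T\subset A\times Y$ be the closure of the image of $({\rm pr}_A,\phi\circ f)$. The fibers of $T\rightarrow Y$ have at most $3$ points, so $T$ is a surface and $T\rightarrow A$ is generically finite. The general fiber of $T\rightarrow A$ is dominated by $\PP^r$, hence is a single point. Thus $A$ is birational to $T$ and $\irr(A)\leq3$. We conclude by Lemma \ref{lelower}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corovariants}] Both ${\rm cohirr}(A)$ and ${\rm stabirr}(A)$ are at most $\irr(A)\leq4$. If ${\rm cohirr}(A)\leq3$, then ${\rm cohirr}(A)=3$ by Lemma \ref{lelower}, and $\irr(A)=3$ by Theorems \ref{theoobs} and \ref{theomain}. If ${\rm stabirr}(A)\leq3$, then ${\rm stabirr}(A)=\irr(A)=3$ by Lemma \ref{lestable}. The three invariants thus coincide.

The dual of a polarization of type $(1,d)$ on an abelian surface has the same type (see \cite[Section 14.4]{BL}), so $\irr(\widehat{A})=\irr(A)$ by Theorem \ref{theomain}. Finally, $A$ is the image of a principally polarized abelian surface under an isogeny, so ${\rm uniirr}(A)\leq3$ by Theorem \ref{theoexist}. The opposite inequality is Lemma \ref{lelower}.
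\end{proof}

\end{document}
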